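\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fn}{\mathfrak n}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ti}{\tilde}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

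\begin{document}

\title{Smooth Gevrey normal forms near an elliptic fixed point are formal invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider germs of real analytic Hamiltonians, with any number of degrees of freedom, at a Diophantine elliptic fixed point with non-degenerate torsion. The Birkhoff normal form of such a germ usually diverges, and Gevrey estimates relate it to the invariant tori only up to exponentially small errors. We prove that it determines their actions and energies exactly: if two germs have the same Birkhoff normal form, then their KAM tori of any given frequency have the same actions and the same energy. It follows that two germs are formally conjugate if and only if a smooth Gevrey symplectic map conjugates them on a union of invariant tori which has density one at the fixed point. This is an elliptic counterpart of the Sternberg--Chen theorem. Conjugacy on a full neighborhood may fail. The proof rests on a quasi-analyticity theorem for small divisor series in any number of frequencies.
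\end{abstract}

\begin{center}
{\Large Les formes normales Gevrey lisses en un point fixe elliptique sont des invariants formels}
\end{center}
\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous montrons que la forme normale de Birkhoff d'un hamiltonien analytique r\'eel, en un point fixe elliptique diophantien de torsion non d\'eg\'en\'er\'ee, d\'etermine exactement les actions et les \'energies des tores KAM, m\^eme lorsqu'elle diverge. Deux tels germes sont formellement conjugu\'es si et seulement si une transformation symplectique Gevrey les conjugue sur une r\'eunion de tores invariants de densit\'e un au point fixe.
\end{abstract}
Keywords: normal forms, small divisors, Gevrey classes, KAM tori, quasi-analyticity.

\section{Introduction}

This article deals with the information carried by a divergent normal form. Near a fixed point, formal changes of coordinates reduce an analytic vector field to a simple model. In the presence of resonances, the changes of coordinates and the model are often divergent. Suppose that two analytic vector fields have the same model. What do their flows have in common? At a hyperbolic point the answer is classical.

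\begin{theo}[Sternberg--Chen theorem]\cite{stern,chen}
Two germs of smooth vector fields at a hyperbolic fixed point which are formally conjugate are smoothly conjugate.
\end{theo}

For an analytic vector field with a Diophantine semi-simple linear part, Iooss and Lombardi \cite{IL} showed that the divergence is at worst of Gevrey type. The model then describes the vector field up to an exponentially small remainder. Stolovitch \cite{sto} took up the problem of removing this remainder, so as to draw exact dynamical conclusions from the formal series. He worked in the Gevrey category, at a hyperbolic point. We address the same problem in the opposite situation, that of an {\bf elliptic} fixed point of a Hamiltonian vector field.

There the model is the Birkhoff normal form, a power series in the action variables. It is integrable, and the true flow is in general not.

\begin{theo}[Divergence theorem]\cite{siegel,PM,kri,fayad}
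Fix a non-resonant elliptic quadratic part in at least two degrees of freedom. For a generic real analytic Hamiltonian with this quadratic part, both the normalizing transformations and the Birkhoff normal form diverge.
\end{theo}

KAM theory recovers part of the integrable picture. If the torsion is non-degenerate, most of the tori of the model survive \cite{Po82,EFK}. Along a family of such tori the Hamiltonian has a smooth Gevrey normal form $h(I)$, as Popov showed \cite{popov}. The function $h$ gives the energy and the frequency of each torus in terms of its actions. Its Taylor series at the fixed point is the Birkhoff normal form. Gevrey classes contain flat functions, so these facts determine $h$ from the Birkhoff normal form only up to an exponentially small error.

The question is therefore one of quasi-analyticity. For small divisor problems with one frequency, questions of this type were raised by Herman \cite{herman}, following Kolmogorov and Arnold. Marmi and Sauzin \cite{MS}, and Carminati, Marmi and Sauzin \cite{CMS}, proved that the solutions of several such problems are determined by their values on any set of frequencies of positive measure. Krikorian \cite[\S1.1]{kri} observes that these properties do not seem strong enough to recover the frequency map from its Taylor series at one point, even for area preserving maps and even if that series converges. He proves that, for twist maps, convergence makes the set covered by invariant circles unusually large.

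{\bf We show that, at an elliptic fixed point of an analytic Hamiltonian, the Birkhoff normal form determines the smooth Gevrey normal form on the KAM tori, with no error at all.} The number of degrees of freedom is arbitrary, and no series is assumed to converge.

\subsection{Definitions}

We identify $\R^{2d}$ with the subspace $w=\bar z$ of $\C^d\times\C^d$, and we set
$$
I_i=z_iw_i,\qquad \{f,g\}=\ii\sum_{i=1}^d\left(\pa_{z_i}f\,\pa_{w_i}g-\pa_{w_i}f\,\pa_{z_i}g\right).
$$
For $k\in\Z^d$ we write $|k|=\sum|k_i|$. We fix $\om\in\R^d$ such that $|k\cdot\om|\geq 2a|k|^{-\tau_0}$ for all $k\neq0$, with $a,\tau_0>0$. We also fix $\tau>\tau_0+d$ and set
$$
\DC=\{\xi\in\R^d\;:\;|k\cdot\xi|\geq a|k|^{-\tau}\text{ for all }k\in\Z^d\setminus\{0\}\}.
$$
This set has density one at $\om$. Indeed, within distance $\rho$ of $\om$ only the conditions with $|k|^{\tau_0+1}\geq a/\rho$ can fail, and the strips where they fail have total width $o(\rho)$.

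\begin{defi}
Let $H=\om\cdot I+O(3)$ be a germ of real analytic function at $0\in\R^{2d}$. Its {\bf Birkhoff normal form} is the unique formal series
$$
B_H(I)=\om\cdot I+\tfrac12 AI\cdot I+\cdots
$$
to which $H$ is conjugate by a formal symplectic map tangent to the identity. We call $H$ {\bf non-degenerate} if the symmetric matrix $A$ is invertible. Two germs are {\bf formally conjugate} if they have the same Birkhoff normal form.
\end{defi}

Let $H$ be non-degenerate. To each $\xi\in\DC$ close to $\om$, the KAM theorem associates a small vector $c=c_H(\xi)\in\R^d$, a number $E_H(\xi)$, and a real analytic symplectic map $K$ close to the identity, such that
\begin{equation}\label{kam}
H\circ K=E_H(\xi)+\xi\cdot(I-c)+O(|I-c|^2).
\end{equation}
See \cite{EFK}. The construction is given in sections \ref{sec-formal} and \ref{sec-face}.

\begin{defi}
The invariant set $K(\{I=c\})$ is the {\bf KAM torus of frequency $\xi$}. Its {\bf actions} are the components of $c_H(\xi)$ and its {\bf energy} is $E_H(\xi)$.
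\end{defi}

When all $c_i$ are positive, the real points of this set form a Lagrangian torus, whose action integrals are the numbers $2\pi c_i$. When some $c_i$ is negative, the set lies in the complex phase space.

\begin{defi}
A germ of smooth function $f$ is {\bf $\beta$-Gevrey} if $|\pa^\al f|\leq C^{|\al|+1}|\al|!^\beta$ for all $\al$, on a fixed neighborhood of the origin. It is {\bf flat} on a set if it vanishes there together with all its derivatives.
\end{defi}

\subsection{Statements}

Let $H$ and $\ti H$ be two non-degenerate real analytic germs with quadratic part $\om\cdot I$. Here is the main result.

\begin{theo}\label{main}
There is a neighborhood $U$ of $\om$ such that the following properties are equivalent.
\begin{enumerate}
\item $H$ and $\ti H$ are formally conjugate.
\item $c_H(\xi)=c_{\ti H}(\xi)$ and $E_H(\xi)=E_{\ti H}(\xi)$ for every $\xi\in U\cap\DC$.
\item $c_H=c_{\ti H}$ on a subset of $U\cap\DC$ of positive measure.
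\end{enumerate}
When they hold, $H$ and $\ti H$ also have the same Birkhoff normal form along each pair of corresponding real Lagrangian tori.
\end{theo}

The second result turns these equalities into a conjugacy.

\begin{theo}\label{gevrey-nf}
Assume that $H$ and $\ti H$ are formally conjugate, and let $\beta>\tau+2$. There exist
\begin{itemize}
\item a closed union $\cK$ of tori $\{I=c\}$ which has density one at $0\in\R^{2d}$,
\item a germ of $\beta$-Gevrey function $h$ at $0\in\R^d$,
\item germs of $\beta$-Gevrey symplectic diffeomorphisms $\Psi,\ti\Psi$ tangent to the identity,
\end{itemize}
such that $H\circ\Psi-h(I)$ and $\ti H\circ\ti\Psi-h(I)$ are both flat on $\cK$.
\end{theo}

\begin{coro}\label{chen}
The germs $H$ and $\ti H$ are formally conjugate if and only if a germ of smooth symplectic diffeomorphism, tangent to the identity, conjugates their flows on an invariant set of density one at the origin. It can then be chosen $\beta$-Gevrey for any $\beta>\tau+2$.
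\end{coro}
\begin{proof}
In one direction, take $\Theta=\Psi\circ\ti\Psi^{-1}$. Conversely, if $\Theta$ is such a conjugacy, then $d(H\circ\Theta-\ti H)$ vanishes on a set of density one at $0$. Hence it is flat at $0$.
\end{proof}

Analyticity is essential. For Gevrey Hamiltonians, adding a flat function of $I$ to an integrable germ changes the actions and leaves the Birkhoff normal form unchanged. The restriction to the KAM tori is also necessary.

\begin{prop}\label{example}
For $d=2$, there are formally conjugate non-degenerate real analytic germs $H,\ti H$ such that no germ of homeomorphism at $0$ carries $H$ to $\ti H$ and conjugates their flows.
\end{prop}

Our proof uses the fixed point in an essential way. It does not apply to the normal form of a symplectic map, nor to the normal form along a single Lagrangian torus.

\subsection{Idea of the proof}

Call $\C^j\times\{0\}$ the {\bf $j$-th face} of the space of actions. It corresponds to invariant tori of dimension $j$. We carry the formal identity from the origin to the first face, then to the second, and so on.

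The first ingredient is a KAM theorem along each face. The relevant quantities are power series in the actions whose coefficients are rational in the frequencies. At a fixed order in the directions normal to the $j$-th face, they only involve small divisors $k\cdot\xi$ for which $k_{j+1},\dots,k_d$ are bounded. We use the counterterm of \cite{EV,EFK}. As in the work of Garay and van Straten \cite{GvS}, the frequencies are variables on which the transformations act. The tools for lower dimensional tori come from \cite{El,Po89,JV}.

The second ingredient is the passage from one face to the next. We cover the $j$-th face by complex curves on which the ratios of the first $j$ frequencies are real and constant. Each curve leaves the previous face at a base point, and contains a sector on which the series converge. A series which vanishes formally gives a holomorphic function on this sector, and this function is flat at the base point by induction.

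Flatness on one curve is not enough. But we have it on almost all curves, so we can choose one whose frequency ratios are extremely close to rationals with a common denominator $q$. The small divisors then cluster near the multiples of $1/q$. Up to a very high order, no resonance comes within distance about $1/q$ of the base point. The function is therefore so small near the base point that it is small in the whole sector. Letting $q$ tend to infinity, we find that it vanishes on almost every curve. Periodic approximation was introduced in perturbation theory by Lochak \cite{lochak}, and the use of very good approximations along a sparse sequence recalls Bernstein's notion of quasi-analyticity.

Finally, we return from the sector to real frequencies by a boundary uniqueness theorem, as in \cite{MS,CMS}. The facts on measure and on functions that we need are collected in appendix \ref{app}. The letter $C$ denotes large constants which may change from line to line.

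\section{Formal normal forms with prescribed frequencies}\label{sec-formal}

Let $\cR$ be the ring generated by $\C[\xi_1,\dots,\xi_d]$ and the inverses of the forms $k\cdot\xi$, $k\in\Z^d\setminus\{0\}$. The Birkhoff normal form of $H+(\xi-\om)\cdot I$ is a series
$$
\cB(\xi;I)=\xi\cdot I+O(I^2)\in\cR[[I]]
$$
with real coefficients, and $\cB(\om;\cdot)=B:=B_H$. The substitution $\xi\mapsto\pa_I\cB(\xi;c)$ is an automorphism of $\cR[[c]]$. We write its inverse as $\xi\mapsto\om+\la(\xi,c)$. Thus the {\bf counterterm} $\la$ is the unique formal solution of
\begin{equation}\label{def-la}
\pa_I\cB(\om+\la;c)=\xi,\qquad \la=\xi-\om+O(c).
\end{equation}
Its differential at $(\om,0)$ is $d\xi-A\,dc$. With $e_1,\dots,e_d$ the standard basis, we set
$$
b_\al(\xi,c)=(\pa_I^\al\cB)(\om+\la;c)\quad(\al\in\N^d),\qquad D_i=\pa_{c_i}+\sum_{m=1}^d b_{e_i+e_m}\pa_{\xi_m}.
$$
The derivation $D_i$ is differentiation in $c_i$ at fixed $\la$. Hence
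\begin{equation}\label{D}
D_i\la=0,\qquad D_ib_\al=b_{\al+e_i},\qquad b_{e_i}=\xi_i.
\end{equation}
For $F\in\cR[[c]]$ we put $\hat F(c)=F(\nabla B(c),c)\in\C[[c]]$. Then
$$
\widehat{D_iF}=\pa_{c_i}\hat F,\qquad \hat\la=0,\qquad \hat b_\al=\pa^\al B.
$$

Let $\ti\la,\ti b_\al$ be the corresponding series for $\ti H$. The symbols $D_i$ and $\hat F$ always refer to $H$. Let $\cQ$ be the algebra generated by the $\la_i,\ti\la_i,b_\al,\ti b_\al$ and all their derivatives in $\xi$. By (\ref{D}) and its analogue for $\ti H$, it is stable under the $\pa_{c_i}$, hence under the $D_i$.

We write $F|_j$ for the series obtained by setting $c_{j+1}=\dots=c_d=0$. We call $(k_{j+1},\dots,k_d)$ the normal part of $k$, and we set $|k|_j=\sum_{i>j}|k_i|$. Let $\gamma>0$ be a constant, which will be fixed in section \ref{sec-const}. We denote by $\cD_j(t,\eta,L;N)$ the set of $\xi\in\C^d$ such that $|\xi-\om|<1/t$ and, for all $0<|k|\leq N$,
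$$
|k\cdot\xi|>t\gamma e^{-\sqrt{|k|}}\ \text{ if }|k|_j\leq2,\qquad |k\cdot\xi|>\eta e^{-\sqrt{|k|}}\ \text{ if }|k|_j\leq L.
$$
We abbreviate $\cD_j(\eta,L)=\cD_j(4,\eta,L;\infty)$ and $\cD_j=\cD_j(\gamma,2)$. Our choice of $\gamma$ will ensure that $\cD_d$ contains all points of $\DC$ near $\om$.

We give order one to $z,w$ and order two to $c$. The next proposition is proved in section \ref{sec-face}.

\begin{prop}\label{estim}
For every $\gamma>0$ there is $r>0$ with the following properties.
\begin{enumerate}
\item Let $F\in\cQ$ and $1\leq j\leq d$, and let $F_m$ be the part of $F|_j$ of degree $m$ in $c$. There is $L\geq2$ such that, for every $\eta>0$, some constant $C$ satisfies
\begin{equation}\label{Fm}
|F_m(\xi,c)|\leq C2^{-m}\quad\text{for }m\geq0,\ |c|<r,\ \xi\in\cD_j(2,\eta,L;4m+L).
\end{equation}
For the components of $\la$, one can take $L=2$.
\item There is a real formal map $K(\xi,c;z,w)=(z,w)+O(2)$ with coefficients in $\cR$, symplectic in $(z,w)$, such that
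$$
(H+\la\cdot I)\circ K\equiv b_0+\xi\cdot(I-c)\mod (I-c)^2 .
$$
Its part of order $n$ is bounded by $C2^{-n}$ for $|c|,|z|,|w|<r$ and $\xi\in\cD_d(2,\gamma,2;2n+2)$. The same holds for $\ti H$.
\end{enumerate}
\end{prop}

It is important that $r$ does not depend on $F$, $L$ or $\eta$. We write $F(\xi,c)=\sum F_m(\xi,c)$ for the sum, when $c\in\C^j$, $|c|<r$ and $\xi\in\cD_j(\eta,L)$.

\begin{lemm}\label{ext}
Given $F,j,L,\eta$ as above, there is a $C^\infty$ function $F^\sharp$ on $\C^d\times\{c\in\C^j:|c|<r\}$ whose Taylor series, at each point with $\xi\in\cD_j(\eta,L)$, is the sum of the Taylor series of the $F_m$. If $F$ has real coefficients, $F^\sharp$ commutes with complex conjugation.
\end{lemm}
\begin{proof}
Apply (\ref{Fm}) with $\eta/2$. It holds on the neighborhood of $\cD_j(\eta,L)$ of radius $\delta_m=e^{-C\sqrt{m+1}}$. Choose a cut-off function $\psi_m$ supported in the neighborhood of radius $\delta_m/2$, equal to $1$ near $\cD_j(\eta,L)$, invariant under conjugation, and with derivatives of order $p$ bounded by $C_p\delta_m^{-p}$. By Cauchy's inequalities, $F^\sharp=\sum\psi_mF_m$ converges locally uniformly with all its derivatives.
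\end{proof}

At such points, the Taylor series of $F^\sharp$ contains no conjugate variables, and summation respects products and derivatives.

Take $j=d$. Since $A$ is invertible, the equation $\la^\sharp(\xi,c)=0$ has a unique small solution $c=c_H(\xi)$ for complex $\xi$ near $\om$. It is smooth, and real for real $\xi$. With $E_H(\xi)=b_0(\xi,c_H(\xi))$, the second part of proposition \ref{estim} gives (\ref{kam}). We shall also see in section \ref{sec-face} that the numbers $b_\al(\xi,c_H(\xi))/\al!$ are the coefficients of the Birkhoff normal form along the torus.

\subsection{Proof of the main theorems \ref{main} and \ref{gevrey-nf}}

Both theorems follow from the next one, whose proof occupies section \ref{sec-qa}.

\begin{theo}[Quasi-analyticity]\label{qa}
There is a neighborhood $U$ of $\om$ such that the following holds for every $F\in\cQ$. If $\hat F=0$, then $F(\xi,c_H(\xi))=0$ for all $\xi\in U\cap\DC$. If $\hat F\neq0$, then $F(\xi,c_H(\xi))\neq0$ for almost all $\xi\in U\cap\DC$.
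\end{theo}

\begin{proof}[Proof of theorem \ref{main}]
The formal equation $\ti\la(\xi,c)=0$ has the unique solution $\xi=\nabla B_{\ti H}(c)$. So $B_H=B_{\ti H}$ if and only if $\hat F=0$ for every component $F$ of $\ti\la$. Likewise, for $\xi\in\DC$ near $\om$, we have $c_H(\xi)=c_{\ti H}(\xi)$ if and only if $\ti\la(\xi,c_H(\xi))=0$.

Theorem \ref{qa} now shows that 3 implies 1, and that 1 implies $c_H=c_{\ti H}$ on $U\cap\DC$. When 1 holds, we apply it again to $F=b_\al-\ti b_\al$. This gives the equality of the energies and of the normal forms along the tori. Finally 2 implies 3, because $U\cap\DC$ has positive measure.
\end{proof}

\begin{proof}[Proof of theorem \ref{gevrey-nf}]
For $j=d$, the bounds of proposition \ref{estim} on terms of order $n$ hold within distance $C^{-1}(n+1)^{-\tau-1}$ of the part of $\DC$ near $\om$. We repeat the proof of lemma \ref{ext} for real $\xi$, with cut-off functions at this scale which are $(\beta-\tau-1)$-Gevrey. The derivatives of order $p$ of the extensions are bounded by
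$$
C^{p+1}p!^{\beta-\tau-1}\sum_n 2^{-n}(n+1)^{(\tau+1)p}\leq C^{p+1}p!^\beta .
$$
So $\la,b_0,K,\ti K$ have $\beta$-Gevrey extensions, which we denote by the same letters. Let $\xi(c)$ be the solution of $\la(\xi,c)=0$, and set
$$
h(c)=b_0(\xi(c),c),\qquad \Psi_0(z,w)=K(\xi(I),I;z,w),\qquad \ti\Psi_0(z,w)=\ti K(\xi(I),I;z,w).
$$
These germs are $\beta$-Gevrey by theorem \ref{komatsu}. The maps $\Psi_0$ and $\ti\Psi_0$ are tangent to the identity.

Let $Y$ be the set of density points of $\{c\in\R_{>0}^d:\xi(c)\in\DC\}$, and let $\cK$ be the closure of $I^{-1}(Y)$. Since $c\mapsto\xi(c)$ is a diffeomorphism, $\cK$ has density one at $0$. For $c\in Y$, the map $\Psi_0$ sends $\{I=c\}$ to a Lagrangian torus with actions $c$ on which $H=h(c)$. {\bf By theorem \ref{main}, the same is true of $\ti\Psi_0$ and $\ti H$, with the same function $h$.}

It remains to make these maps symplectic without moving the tori. We treat $\Psi_0$ by Moser's path method. Write $z_i=\sqrt{I_i}e^{\ii\theta_i}$. Let $\vartheta_0=\sum I_id\theta_i$, which is a polynomial form, and let $\vartheta=\Psi_0^*\vartheta_0-\vartheta_0$. The restriction of $\vartheta$ to each torus $\{I=c\}$, $c\in Y$, is exact. Let $R_\theta$ be the rotation with angles $\theta$, and let $X_\theta$ be its generator. Let $\vartheta'$ be the mean over $\theta\in[0,2\pi]^d$ of
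$$
R_\theta^*\vartheta-\int_0^1R_{t\theta}^*(\iota_{X_\theta}d\vartheta)\,dt .
$$
By Cartan's formula, $d\vartheta'=d\vartheta$. The form $\vartheta'$ is $\beta$-Gevrey, vanishes to second order at $0$, and restricts to zero on each of these tori.

The tori are Lagrangian for all the forms $d\vartheta_0+t\,d\vartheta'$, $0\leq t\leq1$. So the vector field $V_t$ defined by $\iota_{V_t}(d\vartheta_0+t\,d\vartheta')=-\vartheta'$ is tangent to them. If $\varphi$ is its flow at time one, then $\Psi=\Psi_0\circ\varphi$ is symplectic, $\beta$-Gevrey and tangent to the identity. The function $H\circ\Psi-h(I)$ vanishes on $\cK$. It is then flat at the density points of $\cK$, which are dense in $\cK$.
\end{proof}

\subsection{An example}

Let us prove proposition \ref{example}. Take $\om_1,\om_2>0$. Choose numbers $p_n\downarrow0$ such that $\om_2/(\om_1+p_n)$ is an irreducible fraction $l_n/q_n$, where $q_n\geq5$ is increasing. For $m=1$ and $m=3$, set
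$$
H_m=\om\cdot I+\tfrac12(I_1^2+I_2^2)+\sum_n\ep_n\left(I_1^{l_n}I_2^{q_n}\right)^{3/2}\cos m(q_n\theta_2-l_n\theta_1).
$$
Both functions are entire in $(z,w)$ if the $\ep_n$ decrease fast enough. The generating series which normalizes $H_3$ has all its harmonics in $3\Z^2$. The substitution $\theta\mapsto\theta/3$ maps such series to power series, fixes the functions of $I$, and only rescales the Poisson bracket. It maps $H_3$ to $H_1$. So $H_1$ and $H_3$ are formally conjugate.

For both flows, the circle $\Gamma_n=\{I_1=p_n,\ I_2=0\}$ is a periodic orbit with transverse rotation number $l_n/q_n$. We put $H_3$ in resonant normal form along $\Gamma_n$ up to a high finite order, using only harmonics in $3\Z^2$. The same substitution then normalizes $H_1$. The first resonant harmonic has order $3q_n$ in $\rho=\sqrt{I_2}$. Its coefficient is a non-zero multiple of $\ep_n$ plus a function of $\ep_1,\dots,\ep_{n-1}$. We choose $\ep_n$ so that it does not vanish.

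On the level whose energy differs by $\mu$ from that of $\Gamma_n$, the $q_n$-th return map to $\theta_1=0$ then reads
$$
\begin{aligned}
\theta_2&\mapsto\theta_2+C_1\mu+C_2\rho^2+O(\mu^2+\rho^3+|\mu|\rho^2),\\
\rho&\mapsto\rho+C_3\rho^{3q_n-1}\left(\sin(mq_n\theta_2+\theta_0)+O(\rho+|\mu|)\right).
\end{aligned}
$$
Here $C_1C_2C_3\neq0$, and the remainders are analytic in $(\theta_2,\rho,\mu)$. We look for fixed points with $\rho>0$. For small $\mu$ of the appropriate sign, the first line determines $\rho$ as a function of $\theta_2$. The second line then has exactly $2mq_n$ solutions. Hence exactly $2m$ periodic orbits of this type bifurcate from $\Gamma_n$ on each such level.

A conjugacy as in the statement preserves periods and energies. By the uniqueness of the Lyapunov family, it maps $\Gamma_n$ to itself for large $n$. It would then give $2=6$. \qed

\section{Normalization along a face}\label{sec-face}

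In this section we prove proposition \ref{estim}. We fix $j$ and work in the Poisson algebra $\cP=\cR[[z,w,c_1,\dots,c_j]]$, in which $\xi$ and $c$ are parameters. The $k$-th harmonic $f^{[k]}$ of $f$ is the sum of its terms in $z^\al w^{\al'}$ with $\al-\al'=k$. It satisfies $\{f^{[k]},\xi\cdot I\}=\ii(k\cdot\xi)f^{[k]}$.

Set $J_i=I_i-c_i$ for $i\leq j$, and let $z'$ denote the variables $z_i,w_i$ with $i>j$. For $k\in\Z^j$, let $\zeta^k$ be the product of the $z_i^{k_i}$ with $k_i>0$ and the $w_i^{-k_i}$ with $k_i<0$. Each element of $\cP$ has a unique expansion in the monomials
\begin{equation}\label{basis}
\zeta^kJ^\al z'^{\al'}c^\mu .
\end{equation}
The {\bf transverse degree} of this monomial is $2|\al|+|\al'|$. Let $\fn^p$ be the ideal of series whose terms all have transverse degree at least $p$. Then $\{\fn^p,\fn^{p'}\}\subset\fn^{p+p'-2}$. A term of transverse degree $p$ and order $n$ belongs to a harmonic $k\in\Z^d$ with $|k|_j\leq p$ and $|k|\leq n$.

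For $\rho>0$, we give the monomial (\ref{basis}) the weight $2^{-|\al|-|\mu|}\rho^n$, where $n$ is its order. For $V\subset\C^d$, let $\|f\|_{\rho,V}$ be the weighted sum of the suprema on $V$ of the coefficients of $f$. Since $I_i=J_i+c_i$ has norm $\rho^2$, this norm is submultiplicative. On terms of order $n$, a derivative in $z$ or $w$ multiplies it by at most $n/\rho$.

\subsection{Terms of transverse degree at most two}

Set $H_0=H+(\xi-\om)\cdot I$ and $\mathfrak r=\fn^3+\cR[[c]]$.

\begin{lemm}\label{newton}
There are $\rho_*>0$ and a Poisson automorphism $T$ of $\cP$ with the following properties. It fixes $c$, preserves $\cR[[c]]$ and the real structure, and $T-\mathrm{Id}$ raises the order. We have $TH_0\in\xi\cdot I+\mathfrak r$. If $f$ is $H_0$ or one of the coordinates $z_i,w_i,\xi_i$, the parts $(Tf)_n$ of order $n$ satisfy
$$
\sup_n\|(Tf)_n\|_{\rho_*,\,\cD_j(1,\gamma,2;2n+2)}<\infty .
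$$
\end{lemm}
\begin{proof}
We construct $H_{\ell+1}=e^{v_\ell}H_\ell$, where $v_\ell$ is a derivation of the form $\{h,\cdot\}+g(\xi,c)\cdot\pa_\xi$ which raises the order by at least $2^\ell$. Assume that $H_\ell=\xi\cdot I+R+P$, where $R\in\mathfrak r$ has orders in $[3,2^\ell+2)$ and $P$ has order at least $2^\ell+2$. This holds for $\ell=0$.

Given a series $Q$, let $Q'$ be its part of transverse degree at most $2$ and order less than $2^{\ell+1}+2$. Define $h$ and $g$ by
$$
h=-\sum_{k\neq0}\frac{Q'^{[k]}}{\ii\,k\cdot\xi},\qquad Q'^{[0]}+g\cdot I\in\cR[[c]].
$$
The derivation $S(Q)=\{h,\cdot\}+g\cdot\pa_\xi$ maps $\xi\cdot I$ to $-Q'$ modulo $\cR[[c]]$.

Put $Q_0=P$. Let $h_p$ be the Hamiltonian of $S(Q_p)$, and let $Q_{p+1}=\{h_p,R\}$. By induction, $Q_p\in\fn^p$. Take $v_\ell=S(Q_0)+S(Q_1)+S(Q_2)$. The derivations $g\cdot\pa_\xi$ preserve $\mathfrak r$, and $Q_3\in\mathfrak r$. Hence $v_\ell(\xi\cdot I+R)+P$ belongs to $\mathfrak r$, up to terms of order at least $2^{\ell+1}+2$. The series $v_\ell P$ and $v_\ell^2H_\ell$ also have at least this order. So $H_{\ell+1}$ has the required form. We set $T_\ell=e^{v_{\ell-1}}\cdots e^{v_0}$ and $T=\lim T_\ell$.

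We turn to the estimates. Let $V_\ell$ be the set of $\xi$ such that $|\xi-\om|<1+2^{-\ell}$ and
$$
|k\cdot\xi|>(1-2^{-\ell-1})\gamma e^{-\sqrt{|k|}}\qquad\text{for }0<|k|\leq2^\ell+1,\ |k|_j\leq2 .
$$
The neighborhood $V'$ of $V_{\ell+1}$ of radius $\delta=e^{-C2^{\ell/2}}$ lies in $V_\ell$. On it, the divisors used in $v_\ell$ are at least $e^{-C2^{\ell/2}}$. Choose $\rho_0<1$ with $\|H_0\|_{\rho_0,V_0}<\infty$. We shall find decreasing radii $\rho_\ell$ such that, for all $f$,
\begin{equation}\label{lie}
\|e^{v_\ell}f\|_{\rho_{\ell+1},V_{\ell+1}}\leq(1+2^{-\ell})\|f\|_{\rho_\ell,V_\ell}.
\end{equation}
If this holds at the earlier steps, then $\|H_\ell\|_{\rho_\ell,V_\ell}\leq C$. The components $h,g$ of $v_\ell$ are obtained by at most three divisions and two brackets of polynomials of order less than $2^{\ell+2}$. Hence
$$
\rho_\ell^{-2}\|h\|_{\rho_\ell,V'}+\|g\|_{\rho_\ell,V'}\leq \rho_\ell^{-6}e^{C2^{\ell/2}}.
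$$
When $\rho_\ell$ is replaced by $\rho_\ell e^{-\theta}$, the left side is multiplied by at most $e^{-2^\ell\theta}$.

For $0\leq\sigma\leq1$, let $\|\cdot\|_\sigma$ be the norm with radius $\rho_\ell e^{-\theta-(1-\sigma)2^{-\ell}}$ on the $\sigma\delta$-neighborhood of $V_{\ell+1}$. Cauchy's inequalities give, for $\sigma'<\sigma$,
$$
\|v_\ell f\|_{\sigma'}\leq\frac{\ep}{\sigma-\sigma'}\|f\|_\sigma,\qquad \ep=\rho_\ell^{-6}e^{C2^{\ell/2}-2^\ell\theta}.
$$
It follows that $\|v_\ell^pf\|_0\leq(p\ep)^p\|f\|_1$, so $\|e^{v_\ell}f\|_0\leq(1-e\ep)^{-1}\|f\|_1$ when $e\ep<1$. Thus (\ref{lie}) holds with $\theta=6\cdot2^{-\ell}|\log\rho_\ell|+C2^{-\ell/2}$ and $\rho_{\ell+1}=\rho_\ell e^{-\theta-2^{-\ell}}$. We obtain
$$
|\log\rho_{\ell+1}|\leq(1+6\cdot2^{-\ell})|\log\rho_\ell|+C2^{-\ell/2}.
$$
So $\rho_*=\lim\rho_\ell$ is positive.

Finally, $(Tf)_n=(T_\ell f)_n$ for the least $\ell$ with $2^\ell>n$. For this $\ell$ we have $2^\ell+1\leq2n+2$, so $V_\ell$ contains $\cD_j(1,\gamma,2;2n+2)$.
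\end{proof}

\subsection{Terms of higher transverse degree}

We take the same $\rho_*$ for all $j$ and for both Hamiltonians. Call $f\in\cP$ {\bf admissible} if, for each $p$, there is $L$ such that the parts $f_{p,n}$ of transverse degree $p$ and order $n$ satisfy
$$
\sup_n\|f_{p,n}\|_{\rho,\,\cD_j(t,\eta,L;2n+L)}<\infty\qquad\text{for all }\rho<\rho_*,\ t>1,\ \eta>0 .
$$
Admissible series are stable under products, brackets, derivatives in $\xi$, the projection $f\mapsto f^{[0]}$, and the map $f\mapsto\sum_{k\neq0}f^{[k]}/(\ii\,k\cdot\xi)$. Indeed, after increasing $L$, each of these operations costs at most a factor $Ce^{C\sqrt n}$ in order $n$. For $\pa_\xi$, this follows from Cauchy's inequality with smaller values of $t$ and $\eta$. The factor is absorbed by an arbitrarily small decrease of $\rho$.

The series $TH_0\in\xi\cdot I+\mathfrak r$ is admissible. We apply Birkhoff's algorithm to it, by increasing transverse degree. We obtain $\chi\in\fn^3$ such that
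$$
b=e^{\ad_\chi}TH_0\in\xi\cdot I+\mathfrak r
$$
depends only on $\xi$, $c$ and $I$. Each transverse degree of $\chi$ and of $b$ requires finitely many of the operations above. So $\chi$ and $b$ are admissible.

Let us identify $b$. The series $b'=\cB(T\xi;I)$ is the Birkhoff normal form of $H+(T\xi-\om)\cdot I$. Therefore $b=Wb'$, where $W$ is a Poisson automorphism which fixes $\cR[[c]]$ and such that $W-\mathrm{Id}$ raises the order. By the formal Poincar\'e lemma, $\log W=\ad_\psi$ for some $\psi$ of order at least $3$. With $g=\{\psi,b'\}$, we have
$$
b-b'=g+\tfrac12\{\psi,g\}+\cdots,\qquad g^{[0]}=0 .
$$
The left side has only the harmonic $0$. Looking at the terms of lowest order, we get $g=0$. Hence $b=\cB(T\xi;I)$.

Since $b\in\xi\cdot I+\mathfrak r$, we have $\pa_I\cB(T\xi;c)=\xi$ for $c\in\C^j$. By uniqueness in (\ref{def-la}), $T\xi=\om+\la|_j$. Consequently
$$
b=\sum_{\al\in\N^d}\frac{b_\al|_j}{\al!}\,J_1^{\al_1}\cdots J_j^{\al_j}I_{j+1}^{\al_{j+1}}\cdots I_d^{\al_d}.
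$$
Thus $\la|_j$ and all the $b_\al|_j$ are admissible. So is $F|_j$, for every $F\in\cQ$.

For a small $r$ depending only on $\rho_*$, this is the first part of proposition \ref{estim}. The assertion on $\la$ comes directly from lemma \ref{newton}. The second part is the case $j=d$ of that lemma, with $K=(Tz,Tw)$. For $j=d$, the identity $b=e^{\ad_\chi}TH_0$ can be summed in each transverse degree. Where $\la=0$, it shows that the sum of $b$ is the Birkhoff normal form of $H$ along the torus. \qed

\section{Proof of theorem \ref{qa}}\label{sec-qa}

\subsection{The induction statement}\label{sec-const}

Let $M_j$ be the square matrix formed by the first $j$ rows of $(\om,Ae_1,\dots,Ae_{j-1})$. After renumbering the degrees of freedom, we may assume that {\bf all the $M_j$ are invertible}. Indeed, suppose that the first $j$ rows of $(\om,Ae_1,\dots,Ae_j)$ have rank $j$, as they do for $j=d$. The first column is not zero, so one of the others can be deleted without lowering the rank. We renumber $1,\dots,j$ so that it is the last one. Then $M_j$ is invertible, and its first $j-1$ rows have rank $j-1$. We continue with $j-1$.

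For a given $j$ and $k\in\Z^d$, let $\Delta_k\in\cQ$ be the determinant of the matrix with rows
$$
(g,D_1g,\dots,D_jg),\qquad g=\xi_1,\dots,\xi_j,\ k\cdot\xi .
$$
Let $M\in\cQ$ be its upper left minor of size $j$, so that $\hat M(0)=\det M_j$. The set
$$
\Lambda=\{k\in\Z^d:\hat\Delta_k|_j=0\}
$$
is a subgroup which contains $\Z^j$. For $k\notin\Lambda$, let $m_k-1$ be the order of $\hat\Delta_k|_j$ with respect to $c_j$. As $\Delta_k$ is linear in $k$, the integer $m_k$ takes finitely many values. We fix $0<\kappa\leq1/10$ such that $\kappa m_k\leq1/10$ for all $j$ and $k$. These data depend only on $B$.

From now on, all frequency vectors satisfy $|\xi-\om|<\min(1/4,|\om_1|/2)$, and we write $\nu=\xi/\xi_1$. Fix $\gamma_0>0$ such that $|k\cdot\nu|>\gamma_0e^{-\sqrt{|k|}}$ for all $k\neq0$ whenever $\xi\in\DC$.

\begin{defi}
A real vector $\xi$ is {\bf $j$-good} if $|k\cdot\nu|>\gamma_0e^{-\sqrt{|k|}}$ for all $k\neq0$ with $|k|_j\leq2$. It is {\bf $(j,L,\eta)$-good} if, in addition, $|k\cdot\nu|>\eta e^{-\sqrt{|k|}}$ for all $k\neq0$ with $|k|_j\leq L$. It is {\bf $j$-regular} if, for every $L$, it is $(j,L,\eta)$-good for some $\eta>0$.
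\end{defi}

We now fix $\gamma=\kappa\gamma_0|\om_1|/32$. Call a complex number $\sigma$ {\bf oblique} if $|\im\sigma|\geq\kappa|\sigma|/4$. In that case $|t+\sigma|\geq\kappa|t|/4$ for every real $t$. This gives the following rule.
\begin{quote}
$(*)$ If $\xi^0$ is $(j,L,\eta)$-good and $k\cdot(\nu-\nu^0)$ is oblique whenever $|k|_j\leq L$, then $\xi\in\cD_j(\eta',L)$, with $\eta'=\kappa\eta|\om_1|/8$.
\end{quote}
For a $j$-good $\xi^0$ and $L=2$, the conclusion is $\xi\in\cD_j$.

Thick sets and fat sets are defined in appendix \ref{app}. We prove the following statement by induction on $j$.

\begin{prop}\label{induction}
For $0\leq j\leq d$, there are a smooth map $\xi^j$ from a neighborhood of $0\in\R^j$ to $\R^d$, with Taylor series $\nabla B|_j$ at $0$, and a thick and fat Borel set $G_j$ in this neighborhood, with the following properties.
\begin{enumerate}
\item The vector $\xi^j(c)$ is $j$-regular for almost every $c\in G_j$.
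\item Let $F\in\cQ$. If $\hat F|_j=0$, then $F(\xi^j(c),c)=0$ almost everywhere on $G_j$. Otherwise $F(\xi^j(c),c)\neq0$ almost everywhere on $G_j$.
\end{enumerate}
\end{prop}

For $j=0$, take $\xi^0=\om$ and $G_0=\{0\}$. We now assume the statement for $j-1$. We may shrink the neighborhood freely.

\subsection{A family of complex curves}

For $x\in\R^{j-1}$, write $\xi(x)=\xi^{j-1}(x)$, and let $\nu(x)$ be the corresponding vector of ratios. Since $M_j$ is invertible, $u=(\nu_2,\dots,\nu_j)$ is a system of coordinates near $x=0$. Set
$$
G=\{x\in G_{j-1}:\xi(x)\text{ is $j$-good}\}.
$$
By lemma \ref{thick}, this set is thick and fat. The induction hypothesis applied to $k\cdot\xi$ shows that $\xi(x)$ is non-resonant almost everywhere on $G$. By the same lemma, it is then $j$-regular almost everywhere on $G$.

Let $E\subset\{0\}\times\C^{d-j}$ be the annihilator of $\Lambda$, and let $\pi$ be the orthogonal projection of $\C^d$ onto $\C^j\oplus E$. Let $\la^\sharp$ be the extension of $\la|_j$ from $\cD_j$. For real $x$ and complex $s$, both small, consider the system
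\begin{equation}\label{curve}
\pi\la^\sharp(\xi,c)=0,\qquad \xi=t\,(\nu(x)+v),\qquad c=(c_1,\dots,c_{j-1},s).
\end{equation}
The unknowns are $t\in\C$ near $\om_1$, $v\in E$, and $c_1,\dots,c_{j-1}$. The linearized map at the origin is $\pi(\dot t\,\om/\om_1+\om_1\dot v-A\dot c)$. It is invertible because $M_j$ is. So (\ref{curve}) has a unique smooth local solution, which we write as
$$
P(x,s)=(\xi(x,s),c(x,s)).
$$
It is real for real $s$. It satisfies the Cauchy--Riemann equation in $s$ wherever $\xi(x,s)\in\cD_j$. Along this curve,
\begin{equation}\label{phi}
k\cdot\nu(x,s)=k\cdot\nu(x)+\phi_k(x,s),\qquad \phi_k=k\cdot v(x,s).
\end{equation}
The function $\phi_k$ depends only on the normal part of $k$, and it is zero for $k\in\Lambda$. For $k\notin\Lambda$, set $a_k(x)=\pa_s^{m_k}\phi_k(x,0)/m_k!$, the derivative being taken along the real axis.

Fix $F\in\cQ$, and let $L$ be given by proposition \ref{estim}. Call $x\in G$ {\bf generic} if $\xi(x)$ is $j$-regular and the alternative of the induction hypothesis holds at $x$ for each of the series $\la_i$, $M$, $D^\al F$ and $D^\al\Delta_k$. These series form a countable family, so almost every $x\in G$ is generic.

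\begin{lemm}\label{taylor}
Let $x$ be generic. The Taylor series of $P(x,\cdot)$ at $0$ is a series in $s$ alone, with constant term $(\xi(x),x)$. The order in $s$ of $F$ along this formal curve is the order of $\hat F|_j$ with respect to $c_j$, finite or not. For $k\notin\Lambda$, we have $a_k(x)\neq0$ and
\begin{equation}\label{dphi}
\phi_k(x,0)=0,\qquad d_s\phi_k=m_ka_k(x)s^{m_k-1}ds+O(|s|^{m_k}),
\end{equation}
where the remainder is uniform in $x$. Moreover, the Taylor series of $P$ at $(0,0)$ satisfies $\xi=\nabla B(c)$, and the Taylor series of $a_k$ at $0$ is not zero.
\end{lemm}
\begin{proof}
We work with Taylor series at the point $P_0=(\xi(x),x)$, where $\la$ vanishes. The equation $\la=0$ defines a formal graph over $c\in\C^j$. Since $D_i\la=0$, the restriction of $F$ to this graph is
$$
\sum_{\al\in\N^j}D^\al F(P_0)\,(c-x)^\al/\al! .
$$
Let $m$ be the order of $\hat F|_j$ in $c_j$. As $x$ is generic, $D^\al F(P_0)=0$ for $\al_j<m$, and $D_j^mF(P_0)\neq0$ if $m$ is finite. So $F$ has order $m$ along any formal curve in the graph on which $c_j=s$. The same applies to each $\Delta_k$.

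Since $M(P_0)\neq0$, the graph contains a unique formal curve on which $c_j=s$ and $u$ is constant. Along it, column operations replace the last entry $D_jg$ of each row of $\Delta_k$ by $\xi_1\frac{d}{ds}(g/\xi_1)$. This entry is zero in the first $j$ rows. Hence
$$
\Delta_k=M\,\xi_1\,\frac{d}{ds}(k\cdot\nu).
$$
For $k\in\Lambda$, it follows that $k\cdot\nu$ is constant. So this formal curve solves (\ref{curve}). By uniqueness, it is the Taylor series of $P(x,\cdot)$. For $k\notin\Lambda$, it follows that $\phi_k$ has order exactly $m_k$. Taylor's formula gives (\ref{dphi}).

For the last assertion, we make the same computation at the origin, with $x$ as a formal parameter. The graph is then $\xi=\nabla B(c)$.
\end{proof}

For $\rho>0$ and $s_0>0$, consider the sector and the triangle
$$
\begin{aligned}
S(\rho)&=\{s:0<|s|<\rho,\ \kappa/2<\arg s<\kappa\},\\
\mathcal T(s_0)&=\{s_0+\sigma:|\re\sigma|<\im\sigma<\kappa s_0\}.
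\end{aligned}
$$
They intersect when $s_0<\rho/2$. Define a continuous function by
$$
\rho_L(x)=\ep_L\min\left(\{1\}\cup\{|a_k(x)|:k\notin\Lambda,\ |k|_j\leq L\}\right),
$$
where $\ep_L>0$ is small and decreases with $L$. Integrate (\ref{dphi}) along segments and use $\kappa m_k\leq1/10$. For generic $x$ and $|k|_j\leq L$, we find that:
\begin{itemize}
\item $\phi_k(x,s)$ is oblique for $s\in S(\rho_L(x))$;
\item $\phi_k(x,s)-\phi_k(x,s_0)$ is oblique for $0<s_0<\rho_L(x)/2$ and $s\in\mathcal T(s_0)$.
\end{itemize}
By $(*)$, the function
$$
f_x(s)=F(P(x,s))
$$
is defined and holomorphic on $S(\rho_L(x))$. If $\xi(x)$ is $(j,L,\eta)$-good, it coincides there with $F^\sharp(P(x,s))$, where the smooth function $F^\sharp$ depends on $\eta$ but not on $x$. Its asymptotic expansion at $0$ is the series described in lemma \ref{taylor}.

\subsection{Continuation along a curve}

The size of the sector depends on $F$. The next lemma reaches a set of real points which does not. Let
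$$
Z_x=\{s_0\in(0,\rho_2(x)/2):\xi(x,s_0)\text{ is $j$-good}\}.
$$

\begin{lemm}\label{continuation}
Let $x$ be generic. Then $\xi(x,s_0)$ is $j$-regular for almost every $s_0\in Z_x$. If $f_x$ vanishes identically on $S(\rho_L(x))$, then $f_x=0$ almost everywhere on $Z_x$. Otherwise $f_x\neq0$ almost everywhere on $Z_x$.
\end{lemm}
\begin{proof}
We omit $x$ from the notation. Let $\Sigma$ be the union of $S(\rho_2)$ and of the triangles $\mathcal T(s_0)$, $s_0\in Z$. It is open and connected. By $(*)$, we have $\xi(s)\in\cD_j$ on $\Sigma$, so $P$ is holomorphic there.

For $k\notin\Lambda$, the derivative $\phi_k'$ is not identically zero on $\Sigma$, and it is continuous up to the boundary. By theorem \ref{privalov}, it is non-zero almost everywhere on $Z$.

Fix a normal part. By the Borel--Cantelli lemma, almost every real $t$ satisfies
\begin{equation}\label{inhom}
\inf_k\,|k|^{d+1}\,|k\cdot\nu(x)+t|>0,
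\end{equation}
where $k$ runs over the vectors with this normal part. Where $\phi_k'\neq0$, the map $\phi_k$ is a local diffeomorphism of $\R$. So (\ref{inhom}) holds with $t=\phi_k(s_0)$, for all normal parts outside $\Lambda$ and almost every $s_0\in Z$. For $k\in\Lambda$, the number $k\cdot\nu$ keeps its value at $x$. By (\ref{phi}), this proves the first assertion.

Consider such a point $s_0$. Only finitely many functions $\phi_k$ have $k\notin\Lambda$ and $|k|_j\leq L$, and their derivatives at $s_0$ are real and non-zero. So their increments are oblique in a small triangle with vertex $s_0$. By $(*)$ and lemma \ref{ext}, $f(s)$ tends to $f(s_0)$ within this triangle.

Let $\Gamma\subset\Sigma$ be the set where one of these finitely many functions is real. Outside a discrete set, $\Gamma$ is locally a regular analytic arc. The function $f$ is defined and holomorphic on $\Sigma\setminus\Gamma$, because $|k\cdot\nu|\geq|\im\phi_k|$. The small triangles above lie in $\Sigma\setminus\Gamma$.

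We claim that if $f$ vanishes on one component of $\Sigma\setminus\Gamma$, then it vanishes on all of them. Consider an arc of $\Gamma$. At almost every point $s_0$ of the arc, each of our functions $\phi_k$ falls in one of two cases. Either $\phi_k(s_0)$ is not real. Or $\phi_k$ is real along the arc, $\phi_k'(s_0)\neq0$, and $t=\phi_k(s_0)$ satisfies (\ref{inhom}).

Let $s$ tend to $s_0$ from either side, within an angle $\pi/4$ of the normal. In the second case the increment of $\phi_k$ is oblique. So $\xi(s)$ stays in one set $\cD_j(\eta,L)$, which also contains $\xi(s_0)$. Hence $f$ has the same limit from both sides. By theorem \ref{privalov}, if $f$ vanishes on one side of the arc, it vanishes on the other. The claim follows, since $\Sigma$ minus a discrete set is connected.

If $f=0$ on $\Sigma\setminus\Gamma$, its limits at almost all points of $Z$ are zero. Otherwise $f$ vanishes identically on none of the small triangles. By theorem \ref{privalov}, its limits are then non-zero almost everywhere on $Z$.
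\end{proof}

\subsection{Nearly periodic frequencies}

The following lemma is the main step.

\begin{lemm}\label{periodic}
If $\hat F|_j=0$, then $f_x$ vanishes identically on $S(\rho_L(x))$ for almost every $x\in G$.
\end{lemm}
\begin{proof}
Let $G(\eta)$ be the set of generic $x$ for which $\xi(x)$ is $(j,L,\eta)$-good. It is thick by lemma \ref{thick}, and the sets $G(1/n)$ cover almost all of $G$. So we may fix $\eta$ and a point $x\in G(\eta)$ such that
\begin{equation}\label{superdense}
\meas(B(x,\rho)\setminus G(\eta))=O(\rho^\infty).
\end{equation}
Put $S=S(\rho_L(x)/2)$. For $y\in G(\eta)$ near $x$, the functions $f_y$ are holomorphic and uniformly bounded on $S$, and they tend to $f_x$ as $y\to x$. By lemma \ref{taylor}, each $f_y$ tends to zero at the vertex, together with all its derivatives. Fix an integer $b>4\pi/\kappa$. In what follows, constants do not depend on the large integer $q$.

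\medskip
{\it Choice of a curve.} Choose $\theta\in\R^d$ with $\theta_1=\dots=\theta_j=0$ and with $1,\theta_{j+1},\dots,\theta_d$ rationally independent. The vector $\nu(x)$ is non-resonant and its first component is $1$. By Kronecker's theorem, $q\nu(x)\to\theta$ modulo $\Z^d$ along a sequence of integers $q\to\infty$.

In particular there are points $x_q$ with $u(x_q)\in q^{-1}\Z^{j-1}$ and $|x_q-x|=o(1/q)$. Set $N=q^{3b}$. By (\ref{superdense}), for large $q$ there is $y\in G(\eta)$ with
$$
|y-x_q|\leq q^{-2}N^{-1}.
$$
(For $j=1$, we simply have $y=x$.) We still have $q\nu(y)\to\theta$ modulo $\Z^d$, and the first $j$ components of $q\nu(y)$ are within $C/(qN)$ of integers. Hence $q\,k\cdot\nu(y)=k\cdot\theta+o(1)$ modulo $\Z$, uniformly for $|k|\leq4N+L$ and $|k|_j\leq L$. It follows that
\begin{equation}\label{gap}
|k\cdot\nu(y)|\geq\frac1{Cq}\qquad\text{for }|k|\leq4N+L,\quad 0<|k|_j\leq L .
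\end{equation}

\medskip
{\it Bounds on high derivatives.} We regard $F$ and $\la$ as functions of $X=(t,v,c)$, through $\xi=t(\nu(y)+v)$. When $|k|_j=0$, the number $k\cdot\nu$ does not depend on $X$. When $k$ is as in (\ref{gap}) and $|v|\leq1/(Cq)$, it changes by at most half its size. So (\ref{Fm}) applies to all the terms of degree $m\leq N$ on this whole region.

Let $s\in S$ with $|s|\leq1/(Cq)$, and let $X(s)$ be the solution of (\ref{curve}) for the base point $y$. Since $v(y,s)=O(|s|)$, we have two bounds.
\begin{itemize}
\item The sum $\sum_{m\leq N}F_m$ is holomorphic and bounded by $C$ on the polydisc of radius $1/(Cq)$ centered at $X(s)$.
\item For $m>N$, the term $F_m$ is bounded by $C2^{-m}$ on the polydisc of radius $e^{-C\sqrt m}$ centered at $X(s)$. This holds because $\xi(y,s)\in\cD_j(\eta',L)$.
\end{itemize}
Set $n=q^b=N^{1/3}$. Then $\sum_{m>N}2^{-m}e^{Cn\sqrt m}\leq1$ for large $q$. By Cauchy's inequalities, the Taylor polynomial of degree $n$ of $F$ at $X(s)$ is bounded by $C$ on a polydisc of radius $1/(Cq)$. The same holds for $\la$.

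Replace $\la^\sharp$ by this Taylor polynomial in (\ref{curve}). The new system is holomorphic and has the solution $X(s)$. Its first derivatives there, and the inverse of its Jacobian in the unknowns, are bounded by $C$. Its second derivatives are bounded by $Cq^2$ on a polydisc of radius $1/(Cq)$. By the contraction principle, it has a holomorphic solution on the disc of radius $1/(Cq^2)$ around $s$, with values in that polydisc.

This solution has the same $n$-jet at $s$ as the true curve. We substitute it in the Taylor polynomial of $F$ and apply Cauchy's inequality. We obtain
$$
|f_y^{(n)}(s)|\leq C\,n!\,(Cq^2)^n .
$$

\medskip
{\it Conclusion.} Since $f_y$ is flat at the vertex, Taylor's formula along rays gives
$$
|f_y(s)|\leq C\,2^{-q^b}\qquad\text{for }s\in S,\ |s|\leq r_q:=\frac{1}{Cq^2}.
$$
The sector $S$ has opening $\kappa/2$. So, seen from a fixed point $s\in S$, the inner arc of $S\cap\{|\cdot|>r_q\}$ has harmonic measure at least $C_s^{-1}r_q^{2\pi/\kappa}$. The two constants theorem yields
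$$
\log|f_y(s)|\leq C-C_s^{-1}q^{\,b-4\pi/\kappa}.
$$
Let $q\to\infty$. The right side tends to $-\infty$, and $y\to x$. Hence $f_x=0$ on $S$, and so on $S(\rho_L(x))$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of proposition \ref{induction}]
For real $s$, the map $(x,s)\mapsto c(x,s)$ is a local diffeomorphism of $(\R^j,0)$. Define $\xi^j$ by $\xi^j(c(x,s))=\xi(x,s)$. By lemma \ref{taylor}, its Taylor series is $\nabla B|_j$. Let $G_j$ be the image of
$$
G'=\{(x,s):x\in G,\ s\in Z_x\}.
$$
This set does not depend on $F$.

The set $G'$ is the intersection of $G\times\R$, of an open set, and of the set where $\xi(x,s)$ is $j$-good. It is thick by lemma \ref{thick}, applied in the coordinates $(u,s)$.

Let us show that it is fat. The Taylor series of the $a_k$ are not zero. So, near $0$, the set where $\rho_2<\ep$ has measure at most $C\ep^{1/C}$. Since $G$ is fat, there is $C'$ such that $\rho_2>2\rho^{C'}$ on at least half of $G\cap B(0,\rho)$, for all small $\rho$. The pairs $(x,s)$ with such an $x$ and $0<s<\rho^{C'}$ form a set of measure at least $\rho^{C}$. Those for which $\xi(x,s)$ is not $j$-good have measure $O(\rho^\infty)$, by lemma \ref{thick}.

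Property 1 follows from lemma \ref{continuation} and Fubini's theorem. If $\hat F|_j=0$, lemmas \ref{periodic} and \ref{continuation} show that $F\circ P=0$ almost everywhere on $G'$. If $\hat F|_j\neq0$, then $f_x$ has a non-zero asymptotic expansion for generic $x$, by lemma \ref{taylor}. Lemma \ref{continuation} then shows that $F\circ P\neq0$ almost everywhere on $G'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{qa}]
Take $j=d$. Choose $\delta>0$ such that $c_H$ is defined on the complex ball of radius $10\delta$ around $\om$. Let $U$ be the real ball of radius $\delta$ around $\om$. Put $f(\xi)=F^\sharp(\xi,c_H(\xi))$.

We claim that if $f$ vanishes on a set $Z\subset U$ of $d$-good vectors of positive measure, then it vanishes at every $d$-good vector $\xi^0\in U$. By Fubini's theorem, some real line $s\mapsto\xi^0+se$, with $|e|=1$, meets $Z$ in a set of positive length. To each real $s_0$ such that $\xi^0+s_0e$ is a $d$-good point of $U$, attach the triangle
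$$
\{s_0+\sigma:|\re\sigma|<\im\sigma<3\delta\}.
$$
On this triangle $|k\cdot(\xi^0+se)|\geq|k\cdot(\xi^0+s_0e)|/\sqrt2$ for all $k$. So $\xi^0+se\in\cD_d$, and $f(\xi^0+se)$ is holomorphic in $s$. By theorem \ref{privalov}, it vanishes on one of the triangles. Each of them meets the triangle with vertex $0$. Hence $f(\xi^0)=0$, and the claim is proved.

Now $\xi^d$ is a local diffeomorphism and $G_d$ is fat. So $\xi^d(G_d)$ has positive measure in every neighborhood of $\om$. Proposition \ref{induction}, applied to $\la$, gives $c=c_H(\xi^d(c))$ for almost every small $c\in G_d$.

If $\hat F=0$, the proposition shows that $f$ vanishes almost everywhere on $\xi^d(G_d)$ near $\om$. By the claim, $f=0$ on $U\cap\DC$. If $\hat F\neq0$, it shows that $f$ is non-zero at some $d$-good point of $U$. By the claim, the zeros of $f$ in $U\cap\DC$ have measure zero.
\end{proof}

\appendix
\section{Thick sets, boundary values and Gevrey functions}\label{app}

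We write $O(\rho^\infty)$ for a quantity which is $O(\rho^n)$ for every $n$ as $\rho\to0$. The space $\R^0$ is a point of measure one.

\begin{defi}
A measurable set $G\subset\R^n$ is {\bf thick} if $\meas(B(x,\rho)\setminus G)=O(\rho^\infty)$ for almost every $x\in G$. It is {\bf fat} if there is $C$ such that $\meas(G\cap B(0,\rho))\geq\rho^C$ for all small $\rho$.
\end{defi}

Open sets are thick. Thickness is preserved by finite intersections, products with $\R$, diffeomorphisms, and changes on null sets.

\begin{lemm}\label{thick}
Let $\xi$ be a smooth map from a closed cube to the real vectors near $\om$. Assume that $\nu_2,\dots,\nu_j$ are among the coordinates of the cube. Fix $L\geq2$ and $\eta>0$, and let $G$ be the set where $\xi$ is $(j,L,\eta)$-good. Below, $k$ runs over the non-zero vectors with $|k|_j\leq L$.
\begin{enumerate}
\item At almost every point where no $k\cdot\nu$ vanishes, $\inf_k|k|^{d+1}|k\cdot\nu|>0$.
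\item Let $x\in G$ be an interior point of the cube such that $\inf_k|k|^{p}|k\cdot\nu(x)|>0$ for some $p$. Then $\meas(B(x,\rho)\setminus G)=O(\rho^\infty)$.
\end{enumerate}
In particular $G$ is thick. For $L=2$ and $\eta=\gamma_0$, the second assertion applies at any interior point where $\xi=\om$.
\end{lemm}
\begin{proof}
For $2\leq i\leq j$, the derivative of $k\cdot\nu$ with respect to $\nu_i$ is $k_i+O(L)$. So, with finitely many exceptions, either one of these derivatives or $k\cdot\nu$ itself has modulus at least $1$ on the whole cube. For these $k$ and for $\ep<1$, the set $\{|k\cdot\nu|\leq\ep\}$ has measure at most $C\ep$. The Borel--Cantelli lemma gives the first assertion.

At a point $x$ as in the second assertion, the inequalities which define $G$ are strict. They hold with a margin of at least $C^{-1}|k|^{-p}$. In $B(x,\rho)$, they can therefore fail only for $|k|\geq C^{-1}\rho^{-1/(p+1)}$. The sum of $e^{-\sqrt{|k|}}$ over these $k$ is $O(\rho^\infty)$.
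\end{proof}

We also used the classical sublevel estimate. If a smooth function $g$ has a non-zero Taylor series at $0$, then some directional derivative of $g$, of order possibly zero, does not vanish near $0$. Hence $\meas\{|g|<\ep\}\leq C\ep^{1/C}$ in a neighborhood of $0$.

We need the uniqueness theorem of Lusin and Privalov in its local form.

\begin{theo}\cite[chapter III]{koosis}\label{privalov}
Let $Z$ be a set of positive length on a regular analytic arc in $\C$. To each $s\in Z$ attach an open triangle with vertex $s$, bisected by the normal, all the triangles being on the same side of the arc. Let $f$ be holomorphic on their union. If $f$ tends to $0$ at each vertex within the corresponding triangle, then $f$ vanishes identically on one of the triangles.
\end{theo}

This is what the usual proof gives. After straightening the arc and passing to a subset of $Z$, one finds smaller congruent triangles whose union is a Lipschitz domain on which $f$ is bounded. The theorem of F.~and M.~Riesz applies to this domain.

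\begin{theo}\cite{kom79,kom80}\label{komatsu}
For $\beta\geq1$, the class of $\beta$-Gevrey germs is stable under composition and under the implicit function theorem. The flow of a time-dependent vector field which is $\beta$-Gevrey, uniformly on a compact time interval, is $\beta$-Gevrey.
\end{theo}

\end{document}
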